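# The Brill–Noether problem in large genus for bundles of small slope or small rank

Claude

*Autonomous unpublished manuscript*

## Introduction

Throughout, $C$ is a smooth projective complex curve of genus $g$.

The Brill–Noether problem asks how many sections a semistable bundle of rank $n$ and degree $d$ on $C$ can have. It also asks for the dimension of the space $W^{k-1}_{n,d}$ of stable bundles with at least $k$ sections. The expected dimension is
$$\rho(n,d,k)=n^2(g-1)+1-k\bigl(k-d+n(g-1)\bigr).$$

For slopes $\mu=d/n$ between $0$ and $2$, the answer is due to Brambila-Paz, Grzegorczyk and Newstead [B-G-N] and to Mercat [M1]. Every semistable bundle satisfies
$$h^0(E)\le n+\frac{d-n}{g},$$
and the non-empty spaces have dimension $\rho$. The line defined by equality is called $\Delta$. Mercat obtains the inequality by comparing $E$ with a semistable bundle of slope $2$, so his argument stops at that slope.

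We show that, on a very general curve of large genus, both conclusions persist far beyond slope $2$, in every rank, up to a relative error tending to zero.

**Theorem 1.** *Let $0\le\alpha<\varepsilon<1$, and let $C$ be very general of genus $g\ge g_0(\alpha,\varepsilon)$. Suppose that $1\le d/n\le g^{\alpha}$, the rank $n$ being arbitrary. Then every semistable bundle $E$ of rank $n$ and degree $d$ satisfies*
$$h^0(E)\le n+\frac{d-n}{(1-\varepsilon)g}.$$
*Moreover, for $k\ge1$, every irreducible component $Z$ of $W^{k-1}_{n,d}$ satisfies*
$$\rho(n,d,k)\le\dim Z\le\rho(n,d,k)+\frac{\varepsilon}{1-\varepsilon}\,n(d-n).$$

For comparison, $\rho(n,d,n)=n(d-n)+1$.

When the slope is proportional to $g$, the count of parameters predicts a different boundary, the Brill–Noether curve. To first order its equation is $d=g\,n(k-n)/k$. We confirm this prediction for ranks which may grow with the genus.

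**Theorem 2.** *Let $0\le\alpha<\varepsilon<1$, and let $C$ be very general of genus $g\ge g_0(\alpha,\varepsilon)$. If a semistable bundle of rank $n$ and degree $d$ has $k>n$ independent sections, and $\min(n,k-n)\le g^{\alpha/2}$, then*
$$d\ge(1-\varepsilon)\,g\,\frac{n(k-n)}{k}.$$
*Moreover, if $n\le g^{\alpha/2}$, $d/n\le(1-\varepsilon)g-1$ and $k\geq 1$, every irreducible component $Z$ of $W^{k-1}_{n,d}$ satisfies*
$$\rho(n,d,k)\le\dim Z\le\rho(n,d,k)+\varepsilon gnk.$$

Both non-existence bounds are asymptotically attained. They therefore determine the upper boundary of the Brill–Noether map, sought in Mercat's problem [N, Question 3.1], in two regimes:

- For slopes $g^{o(1)}$ and all ranks, the boundary is asymptotic to $\Delta$.
- For ranks $g^{o(1)}$ and slopes $\theta g$ with $\theta<1$, it tends to the curve $k/n=1/(1-\theta)$.

There are two consequences for Mercat's conjecture [M3]. Its inequality for small slopes holds exactly, in all ranks, up to slope $g^{\alpha}$ for any $\alpha<1/2$. The Clifford index in rank $n=g^{o(1)}$ is asymptotic to $g/2$.

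These results are not a complete solution. They do not decide non-emptiness triple by triple, and $g_0$ is not computed. They also leave open the case where the slope is proportional to $g$ and both $n$ and $k-n$ exceed $\sqrt g$.

**Chapter 1** fixes notation and recalls earlier work. **Chapter 2** proves Theorem 1. As in [M1], the central object is the dual $D(E)$ of the kernel of evaluation. We show that all its Harder–Narasimhan slopes are at least nearly $g$, using an estimate from hyperbolic geometry. **Chapter 3** proves Theorem 2. There the $3g-3$ moduli of the curve provide sections of a normal sheaf, to which the same estimate applies.

## Chapter 1: The setting

Part A contains the definitions. Part B describes earlier results and states those that we use.

### A- Brill–Noether spaces and dual spans

**Notation.** The canonical bundle is $K$. The largest and smallest Harder–Narasimhan slopes of a bundle $F$ are $\mu_{\max}(F)$ and $\mu_{\min}(F)$. Both are additive under tensor product, and exterior powers of a semistable bundle are semistable.

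For $V\subset H^0(E)$ we put
$$D(E,V)=\ker(V\otimes\mathcal O\to E)^*,\qquad D(E)=D\bigl(E,H^0(E)\bigr).$$
We do not assume that $V$ generates $E$. The degree of $D(E,V)$ equals that of the subsheaf generated by $V$. It is therefore at most $\deg E$ when $E$ is semistable and $V\ne0$.

**The Petri map.** Let $k\ge1$ and $d\le n(g-1)$. Every component of $W^{k-1}_{n,d}$ has dimension at least $\rho(n,d,k)$. The Petri map
$$H^0(E)\otimes H^0(E^*\otimes K)\to H^0(E\otimes E^*\otimes K)$$
has kernel $P(E)=H^0(D(E)^*\otimes E^*\otimes K)$. At a point with $h^0(E)=k$, the tangent space of $W^{k-1}_{n,d}$ has dimension $\rho(n,d,k)+\dim P(E)$ (see [M1]). Thus, if a general member $E$ of a component $Z$ has exactly $k'$ sections,
$$\dim Z\le\rho(n,d,k')+\dim P(E).\tag{1}$$

**Very general curves.** Let $\mathcal C\to S$ be the universal curve with level $3$ structure. The base is smooth and irreducible, with tangent spaces $H^1(T_C)$. Outside countably many proper closed subsets of $S$, the following properties hold.

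**(G1)** If $C$ carries a semistable bundle of rank $n$ and degree $d$ with at least $k$ sections, then so does every smooth curve of genus $g$.

**(G2)** Every morphism from $C$ to a Grassmannian $G$ lies on an irreducible component of $\mathrm{Hom}_S(\mathcal C,G\times S)$ which dominates $S$.

Indeed, the curves carrying a bundle of a given type $(n,d,k)$ form a constructible set. If this set is dense, it is all of $S$, by semistable reduction and semicontinuity ([La], [M1, Chap. 1, Lemme B-3]). We remove the closures of the non-dense sets, and the closures of the non-dense images of components of the Hom schemes.

### B- Earlier results

On the side of existence, the main general theorems are those of Teixidor i Bigas [Te] and of [B-M-N-O]. The problem is solved for $\mu\le2$ in [B-G-N], [M1] and [M2].

For larger slopes, the closest upper bound is that of Feyzbakhsh and Li [F-L]. They prove it on curves generating the Picard group of a K3 surface, so it also holds on a very general curve. For $0\le\mu\le g-1$ it reads
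$$\frac{h^0(E)}{n}<1+\frac{g\mu^2}{4(g-1)^2}+\frac1g .$$
It bounds $g(h^0/n-1)$ by about $1+\mu^2/4$, where Theorem 1 gives the asymptotically sharp value $\mu-1$.

Let $\gamma$ be the Clifford index of $C$, equal to $\lfloor (g-1)/2\rfloor$ for a general curve. Let $\mathrm{Cliff}_n(C)$ be the minimum of $\mu-2h^0/n+2$ over semistable bundles of rank $n$ with $\mu\le g-1$ and $h^0\ge2n$. Mercat's conjecture ([M3], [L-N]) predicts that $\mathrm{Cliff}_n(C)=\gamma$, and that
$$h^0(E)\le n+\frac{d-n}{\gamma+1}\qquad\text{for }1\le\mu\le\gamma+2.\tag{2}$$
Bakker and Farkas [B-F] proved $\mathrm{Cliff}_2=\gamma$ on a general curve. On the K3 sections above, $\mathrm{Cliff}_n=\frac2n\bigl(g-1-\lfloor g/n\rfloor\bigr)$ for $n\ge2$ and $g\ge n^2$ [F-L]. In particular, Theorem 2 is false on those curves.

We shall use the following three theorems.

**B-1 Theorem** (Narasimhan–Seshadri [N-S], in the form of [D]). *A stable bundle on a compact hyperbolic Riemann surface has a Hermitian metric whose curvature is a constant multiple of the area form times the identity.*

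**B-2 Theorem** (Magee–Puder–van Handel [M-P-vH, Theorem 1.2]). *Let $X_0$ be a closed connected orientable hyperbolic surface whose first positive Laplace eigenvalue $\lambda_1$ is at least $1/4$. As the degree tends to infinity, a uniformly random covering of $X_0$ is connected with probability tending to one, and its $\lambda_1$ tends to $1/4$ in probability.*

Take for $X_0$ the Bolza surface, which has genus $2$ and $\lambda_1>3$ [J]. Its coverings of degree $g-1$ give surfaces $X_g$ of every large genus $g$, with $\lambda_1(X_g)\to1/4$ and injectivity radius bounded below.

**B-3 Theorem** (Bhosle–Brambila-Paz–Newstead [B-B-N]). *On a general curve, $D(L,V)$ is semistable for a general generated linear series $(L,V)$.*

For each $r\ge1$, classical Brill–Noether theory provides such a series with $\dim V=r+1$ and degree $r+\lceil rg/(r+1)\rceil$. We write $D_r=D(L,V)$. This is a semistable bundle of rank $r$ and of the same degree, generated by $V^*\subset H^0(D_r)$.

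## Chapter 2: The line $\Delta$ beyond slope 2

Part A gives rough bounds on sections, valid in all ranks. In Part B we combine them to bound the slopes of $D(E)$ from below. Part C deduces Theorem 1.

From now on we fix $0<\eta\le1/10$. The curve $C$ is very general, and $g$ is large in terms of $\eta$ alone. In particular $2g^{1-\eta}\le\eta g$.

### A- Rough bounds on sections

The first estimate uses standard analytic tools: Kato's inequality, the Poincaré inequality and the Bergman function. The use of $\lambda_1$ to constrain linear series goes back to Yang–Yau and Li–Yau (see [L-Y]). The exponent is analogous to that in the multiplicity bounds of Sarnak and Xue [S-X].

**A-1 Proposition.** *Let $0\le\theta\le1-2\eta$. If $F$ is a bundle on $C$ with $\mu_{\max}(F)\le\theta g$, then*
$$h^0(F)\le g^{\theta+\eta}\operatorname{rk}F.$$

*Proof.* By the Harder–Narasimhan filtration we may assume that $F$ is semistable, of slope $\mu$ with $0\le\mu\le\theta g$. By (G1) we may replace $C$ by $X_g$. Passing to Jordan–Hölder factors, we may then assume that $F$ is stable.

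Give $F$ the metric of Theorem B-1 of Chapter 1. Integrals and $L^p$ norms are taken for the hyperbolic area divided by its total mass $4\pi(g-1)$.

Put $\kappa=\mu/(2g-2)$. On the unit disc covering $X_g$, there is a holomorphic frame in which the norm $f=|s|$ of a holomorphic section is given by
$$f^2=(1-|z|^2)^{2\kappa}\sum_i|s_i(z)|^2.\tag{3}$$
For $t>0$ let $f_t=(f^2+t)^{1/2}$. A sum of log-subharmonic functions is log-subharmonic, and $\nabla^2\log(1-|z|^2)=-1$ for the hyperbolic Laplacian. Hence $\nabla^2\log f_t\ge-\kappa$.

Define $p>1$ by $1/p=\theta+\eta/2$. Integration by parts gives
$$\int|\nabla f_t^{\,p}|^2=-\frac p2\int f_t^{2p}\,\nabla^2\log f_t\le\frac{p\kappa}{2}\int f_t^{2p}.$$
Since $p\theta\le1-\eta/2$ and $\lambda_1(X_g)\to1/4$, for large $g$ we have
$$\frac{p\kappa}{2\lambda_1}\le\frac{p\theta\, g}{4\lambda_1(g-1)}\le1-\frac\eta4 .$$
Apply the Poincaré inequality $\int u^2-(\int u)^2\le\lambda_1^{-1}\int|\nabla u|^2$ to $u=f_t^{\,p}$, and let $t\to0$. With $c=4/\eta$, we obtain
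$$\|f\|_{2p}\le c^{1/(2p)}\|f\|_p .$$
If $p\le2$, then $\|f\|_p\le\|f\|_2$. If $p>2$, Hölder's inequality gives $\|f\|_p\le\|f\|_2^{1/(p-1)}\|f\|_{2p}^{(p-2)/(p-1)}$. In both cases
$$\|f\|_{2p}^2\le c\,\|f\|_2^2.\tag{4}$$

Now centre the disc at a point $x$. A disc $|z|<r_0$ embeds in $X_g$, with $r_0$ independent of $x$ and $g$. By (3), $f^{2p}$ is a subharmonic function multiplied by $(1-|z|^2)^{2p\kappa}$, and $0\le2p\kappa\le2$. The mean value inequality therefore gives
$$f(x)^{2p}\le c'g\,\|f\|_{2p}^{2p},$$
with an absolute constant $c'\ge1$. Together with (4), this yields
$$|s(x)|^2\le cc'g^{1/p}\|s\|_2^2\le g^{\theta+\eta}\|s\|_2^2 .$$

So the evaluation map $H^0(F)\to F_x$ has squared operator norm at most $g^{\theta+\eta}$. Its rank is at most $\operatorname{rk}F$. An orthonormal basis $(\sigma_j)$ of $H^0(F)$ thus satisfies $\sum_j|\sigma_j(x)|^2\le g^{\theta+\eta}\operatorname{rk}F$. Integrating over $x$ proves the proposition. ◇

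For a coherent sheaf $\mathcal F$, let $\mathcal F_\theta$ be the step of its Harder–Narasimhan filtration formed by the torsion and the factors of slope $>\theta g$.

**A-2 Corollary.** *For $0\le\theta\le1-2\eta$ and every coherent sheaf $\mathcal F$ on $C$,*
$$h^0(\mathcal F)\le\deg\mathcal F_\theta-\theta g\operatorname{rk}\mathcal F_\theta+2g^{\theta+\eta}\operatorname{rk}\mathcal F .$$

*Proof.* The torsion contributes its degree, and A-1 applies to $\mathcal F/\mathcal F_\theta$. Twist each factor of slope $\nu>\theta g$ down by $\lceil\nu-\theta g\rceil$ points and apply A-1. The factor has at most $\nu-\theta g+1+g^{\theta+\eta}$ sections per unit of rank. ◇

For small slopes, tensor powers give a much stronger bound.

**A-3 Lemma.** *Let $0\le\alpha\le1-\eta$. Let $F$ be a bundle of rank $r$ generated by $W\subset H^0(F)$, with $\mu_{\max}(F)\le g^\alpha$. Then*
$$\dim W-r\le g^{\alpha-1+3\eta}\,r .$$

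*Proof.* Choose a local coordinate $z$ and a local frame $e_1,\dots,e_r$ at a point. Order the monomials $z^ae_i$ first by $a$ and then by $i$. The initial monomial of a section is the least one occurring in its expansion.

Let $A_i$ be the set of those $a$ for which $z^ae_i$ is the initial monomial of an element of $W$. Then $\sum_i|A_i|=\dim W$. Each $A_i$ contains $0$, because $W$ generates $F$.

For $F^{\otimes j}$, order the monomials by the power of $z$ and then lexicographically. The initial monomial of a tensor product of sections is the product of their initial monomials, and sections with distinct initial monomials are independent. Non-empty finite sets of integers satisfy $|A+B|\ge|A|+|B|-1$. Therefore
$$h^0(F^{\otimes j})\ge\sum_{i_1,\dots,i_j}|A_{i_1}+\dots+A_{i_j}|\ge r^j+j\,r^{j-1}(\dim W-r).$$

Take $j=\lfloor\eta g^{1-\alpha}\rfloor$, so that $j\ge\frac\eta2g^{1-\alpha}\ge g^{1-\alpha-\eta}$. Then $\mu_{\max}(F^{\otimes j})\le\eta g$, and A-1 gives $h^0(F^{\otimes j})\le g^{2\eta}r^j$. The lemma follows. ◇

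### B- The slopes of the dual span

For $E$ stable of slope $<2$, Mercat shows that $\mu_{\min}(D(E))\ge2g$ [M1, Chap. 2, Lemme C-2]. The following proposition takes the place of that lemma.

**B-1 Proposition.** *Let $\alpha\ge0$. Let $E$ be semistable with $\mu(E)\le g^\alpha$, and let $V\subset H^0(E)$ with $D(E,V)\ne0$. Then*
$$\mu_{\min}\bigl(D(E,V)\bigr)\ge(1-\alpha-4\eta)g .$$

We first isolate the factor of least slope, by a construction going back to Paranjape–Ramanan [P-R] and Butler [Bu].

**B-2 Lemma.** *Let $E$ be semistable, and let $V\subset H^0(E)$ with $D(E,V)\neq0$. Let $Q$ be the last Harder–Narasimhan quotient of $D(E,V)$. Then $\mu(Q)>0$, and there are a subspace $W\subset V$ and an exact sequence of non-zero bundles*
$$0\to Q^*\to W\otimes\mathcal O\to F\to0\tag{5}$$
*such that $W\subset H^0(F)$, $W^*\subset H^0(Q)$ and $\mu_{\max}(F)\le\mu(E)$.*

*Proof.* Put $M=D(E,V)^*$. A subbundle of a trivial bundle has degree $\le0$, and it is trivial if its degree is $0$. Since $H^0(M)=0$, all the slopes of $M$ are negative. In particular $\mu(Q)>0$.

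Let $W$ be the smallest subspace of $V$ such that $Q^*\subset W\otimes\mathcal O$. Define $F$ by (5). It is a bundle because $Q^*$ is a subbundle, and it is non-zero because its degree is positive. The minimality of $W$ means that $W^*\to H^0(Q)$ is injective. The vanishing of $H^0(Q^*)$ means that $W\to H^0(F)$ is injective.

Evaluation induces a map $F\to E$. Its kernel is $\bigl(M\cap(W\otimes\mathcal O)\bigr)/Q^*$, a subsheaf of $M/Q^*$. This kernel is thus zero or has only negative slopes. The image is a subsheaf of $E$, and $\mu(E)\ge0$. Hence $\mu_{\max}(F)\le\mu(E)$. ◇

*Proof of B-1.* Write $\mu(Q)=\theta g$, and suppose that $\theta<1-\alpha-4\eta$. As $\theta>0$, we may apply A-1 to $Q$ and A-3 to $F$. Since $\operatorname{rk}Q=\dim W-\operatorname{rk}F$, we get
$$\dim W\le h^0(Q)\le g^{\theta+\eta}\operatorname{rk}Q\le g^{\theta+\alpha-1+4\eta}\operatorname{rk}F<\operatorname{rk}F .$$
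This contradicts (5). ◇

A lower bound on the slopes of $D(E)$ also controls the Petri map.

**B-3 Lemma.** *Let $E$ be semistable of rank $n$, and let $m=\operatorname{rk}D(E)>0$. If $\mu(E)+\mu_{\min}(D(E))\ge(1-\delta)g$ with $\delta\ge0$, then*
$$\dim P(E)\le(\delta+3\eta)\,g\,nm .$$

*Proof.* The bundle $D(E)^*\otimes E^*\otimes K$ has rank $nm$, and its slopes are at most $(1+\delta)g$. Apply A-2 with $\theta=1-2\eta$. ◇

### C- Non-existence and dimension

*Proof of Theorem 1.* Take $\eta=(\varepsilon-\alpha)/10$, and put $m=\operatorname{rk}D(E)$. We show that
$$m\le\frac{d-n}{(1-\varepsilon)g}.\tag{6}$$
Since $h^0(E)\le n+m$, this gives the first assertion. We may assume that $m>0$.

Let $I\subset E$ be the subsheaf generated by the sections. Being generated, it splits as $I=I'\oplus\mathcal O^a$ with $H^0(I'^*)=0$. Let $n'$ and $d'$ be the rank and degree of $I'$. Then $h^0(E)=m+n'+a$. The sequence
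$$0\to I^*\to H^0(E)^*\otimes\mathcal O\to D(E)\to0$$
shows that $\deg D(E)=d'$ and $h^0(D(E))\ge m+n'$.

By B-1, all the slopes of $D(E)$ are at least $\theta g$, where $\theta=1-\alpha-4\eta$. Corollary A-2 gives
$$n'\le h^0(D(E))\le d'-\theta gm+\eta gm\le d'-(1-\varepsilon)gm .$$
As $E$ is semistable of slope $\mu\ge1$, we have $d'-n'\le(\mu-1)n'\le d-n$. This proves (6).

Next, B-1, B-3 and (6) give
$$\dim P(E)\le(\alpha+7\eta)\,gnm\le\frac{\varepsilon}{1-\varepsilon}\,n(d-n).$$
This also holds when $m=0$, since then $P(E)=0$. For large $g$ we have $d\le n(g-1)$, so $\rho(n,d,k')\le\rho(n,d,k)$ whenever $k'\ge k$. The bound on $\dim Z$ now follows from (1). ◇

Let $\Phi(\mu)$ be the supremum of $h^0(E)/\operatorname{rk}E$ over the semistable bundles on $C$ of any rank and of slope at most $\mu$.

**C-1 Corollary.** *Let $\mu=\mu(g)>1$ satisfy $\log\mu/\log g\to0$. On very general curves, as $g\to\infty$,*
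$$\Phi(\mu)-1\sim\frac{\mu-1}{g}.$$

*Proof.* The upper bound follows from Theorem 1 with $\varepsilon$ arbitrarily small, together with the inequality $h^0\le n$ for slopes $<1$.

For the lower bound take $r=\lceil g/(\mu-1)\rceil$. The bundle $D_r$ has slope at most $1+g/r\le\mu$. Hence $\Phi(\mu)-1\ge1/r\ge(\mu-1)/(g+\mu-1)$. ◇

**C-2 Corollary.** *Let $0\le\alpha<1/2$. On a very general curve of large genus, Mercat's inequality (2) holds for every semistable bundle, of any rank, with $1\le\mu\le g^\alpha$.*

*Proof.* Choose $\alpha<\varepsilon<1/2$. For large $g$ we have $(1-\varepsilon)g\ge\gamma+1$. ◇

**C-3 Remark.** Some error term is necessary as soon as the slope reaches $2$. The semistable bundle $D(K)$ has rank $g-1$, degree $2g-2$ and at least $g$ sections, so it lies strictly above $\Delta$.

## Chapter 3: Bundles of small rank

We now drop the restriction on the slope and use the deformations of the curve instead. Part A proves the analogue of Proposition B-1 of Chapter 2. Part B deduces Theorem 2 and its consequences. The conventions on $\eta$ and $g$ are unchanged.

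### A- Maps to Grassmannians

The count of moduli by the normal sheaf is classical (see [A-C]). We combine it with Corollary A-2 of Chapter 2.

**A-1 Proposition.** *Let $f:C\to G$ be a non-constant morphism to a Grassmannian of dimension at most $g^\alpha$. Then*
$$\mu_{\max}(f^*T_G)\ge(1-\alpha-2\eta)g .$$

*Proof.* Put $\theta=1-\alpha-2\eta$, and suppose that $\mu_{\max}(f^*T_G)<\theta g$. Since $T_G$ is generated, $\theta>0$.

By (G2), $f$ lies on a component $H$ of the Hom scheme which dominates $S$. Give $H$ its reduced structure. The inequality on $\mu_{\max}$ is an open condition, and $H\to S$ is smooth on a dense open set. We may therefore move $(C,f)$ to a point where $H\to S$ is smooth, keeping the inequality and keeping $C$ very general.

At such a point, $f$ extends to every first-order deformation of $C$. This means that $H^1(T_C)\to H^1(f^*T_G)$ is zero. Define the coherent sheaf $\mathcal N$ by
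$$0\to T_C\to f^*T_G\to\mathcal N\to0 .$$
Then $h^0(\mathcal N)\ge3g-3$.

Let $r=\operatorname{rk}\mathcal N_\theta$. The inverse image of $\mathcal N_\theta$ in $f^*T_G$ has rank $r+1$ and degree $\deg\mathcal N_\theta-(2g-2)$. Its slope is less than $\theta g$, so
$$\deg\mathcal N_\theta-r\theta g\le\theta g+2g-2 .$$
As $\operatorname{rk}\mathcal N\le g^\alpha$, Corollary A-2 of Chapter 2 gives
$$3g-3\le\theta g+2g-2+2g^{\theta+\eta+\alpha}\le(3-2\eta)g-2+2g^{1-\eta}\le(3-\eta)g-2 .$$
This is impossible once $\eta g>1$. ◇

**A-2 Proposition.** *Let $E$ be semistable of rank $n$, and let $V\subset H^0(E)$ with $m=\operatorname{rk}D(E,V)>0$. If $\min(n,m)\le g^{\alpha/2}$, then*
$$\mu(E)+\mu_{\min}\bigl(D(E,V)\bigr)\ge(1-\alpha-4\eta)g .$$

*Proof.* Put $\ell=\lceil1/\eta\rceil+1$. For any pair $(E,V)$ with $E$ semistable and $D(E,V)\ne0$, let $Q$, $W$ and $F$ be as in Lemma B-2 of Chapter 2.

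*Step 1: for any such pair with $\dim W\le\ell g^{\alpha/2}$, we have $\mu(E)+\mu(Q)\ge(1-\alpha-3\eta)g$.*

The sequence (5) defines a morphism $f$ to a Grassmannian of dimension at most $\ell^2g^\alpha\le g^{\alpha+\eta}$. It is non-constant because $\deg Q>0$. We have $f^*T_G=Q\otimes F$, whose largest slope is at most $\mu(Q)+\mu(E)$. Apply A-1.

*Step 2: if $E'$ is semistable of rank $n'\le g^{\alpha/2}$ and $h^0(E')\ge\ell n'$, then $\mu(E')\ge(1-\alpha-4\eta)g$.*

We may assume that $\mu(E')\le g$. Choose $V'\subset H^0(E')$ of dimension $\ell n'$. The bundle $D(E',V')$ has rank at least $(\ell-1)n'$ and degree at most $n'g$. Its smallest slope is thus at most $\eta g$. Apply Step 1 to $(E',V')$.

*Step 3: conclusion.*

Return to the pair of the statement. If $\dim W\le\ell g^{\alpha/2}$, Step 1 applies. Otherwise both $E$ and $Q$ have more than $\ell g^{\alpha/2}$ sections. Both are semistable of non-negative slope, and one of them has rank at most $g^{\alpha/2}$. Apply Step 2 to that one. ◇

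### B- The Brill–Noether curve

*Proof of Theorem 2.* Take $\eta=(\varepsilon-\alpha)/10$.

Let $E$ be semistable with $h^0(E)\ge k>n$. Then $\operatorname{rk}D(E)\ge k-n$. Replacing a space of sections by a hyperplane lowers the rank of the dual span by at most one. We can therefore choose $V$ with $\operatorname{rk}D(E,V)=k-n$. Since $\deg D(E,V)\le d$, Proposition A-2 gives
$$\frac{dk}{n(k-n)}=\frac dn+\frac d{k-n}\ge\mu(E)+\mu_{\min}\bigl(D(E,V)\bigr)\ge(1-\varepsilon)g .$$
This is the first assertion.

For the second, let a general $E\in Z$ have exactly $k'\ge k$ sections. Proposition A-2 and Lemma B-3 of Chapter 2 give $\dim P(E)\le\varepsilon gnk'$. The hypothesis on the slope gives
$$\rho(n,d,k)-\rho(n,d,k')=(k'-k)\bigl(k'+k+n(g-1)-d\bigr)\ge(k'-k)\,\varepsilon gn .$$
By (1), $\dim Z\le\rho(n,d,k)+\varepsilon gnk$. ◇

**B-1 Remark.** For $n\le g^{\alpha/2}$, the theorem has content for only finitely many triples $(n,d,k)$ in each genus, and its conclusions are constructible conditions on the curve. In this range it therefore holds on a non-empty Zariski open subset of the moduli space.

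**B-2 Corollary.** *Let $N(g)\to\infty$ with $\log N(g)/\log g\to0$, and let $0\le\theta<1$. Let $\Lambda_g(\theta)$ be the maximum of $h^0(E)/\operatorname{rk}E$ over the semistable bundles of rank at most $N(g)$ and slope at most $\theta g$ on a general curve of genus $g$. Then*
$$\lim_{g\to\infty}\Lambda_g(\theta)=\frac1{1-\theta}.$$

*Proof.* For every $\varepsilon>0$ and large $g$, Theorem 2 gives $(1-\varepsilon)\bigl(1-1/\Lambda_g(\theta)\bigr)\le\theta$. This proves the upper bound.

For the lower bound, the trivial bundle settles $\theta=0$. Otherwise fix integers $1\le i\le r$ with $i/(r+1)<\theta$. The bundle $\bigwedge^iD_r$ is semistable. Its rank is independent of $g$, and its slope is $ig/(r+1)+O(1)$.

The map $\bigwedge^iV^*\to H^0(\bigwedge^iD_r)$ is injective. Indeed, an element of its kernel has zero exterior product with each evaluation functional of $V$. These functionals span $V^*$, and $i<\dim V$, so the element is zero. For large $g$ we conclude that
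$$\Lambda_g(\theta)\ge\binom{r+1}{i}\Big/\binom ri=\frac1{1-i/(r+1)} .$$
Let $i/(r+1)$ tend to $\theta$. ◇

**B-3 Corollary.** *Let $0\le\alpha<\varepsilon<1$. On a general curve of large genus, for all $n\le g^{\alpha/2}$,*
$$\frac{(1-\varepsilon)g}2-2\le\mathrm{Cliff}_n(C)\le\Bigl\lfloor\frac{g-1}2\Bigr\rfloor .$$

*Proof.* Direct sums of copies of a minimal pencil give the upper bound. As in B-1, it suffices to prove the lower bound on a very general curve.

Let $E$ be semistable of rank $n$, with $\mu\le g-1$ and $\lambda=h^0(E)/n\ge2$. Put $g'=(1-\varepsilon)g$. Apply Corollary A-2 of Chapter 2 with $\eta=(1-\varepsilon)/12$ and $\theta=1-2\eta$. It gives $\lambda\le3\eta g=g'/4$. By Theorem 2,
$$\mu-2\lambda+2\ge g'-\frac{g'}\lambda-2\lambda+2 .$$
The right side is concave in $\lambda$, and it equals $g'/2-2$ at both $\lambda=2$ and $\lambda=g'/4$. ◇
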